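\documentclass[twocolumn,amsmath,amssymb,floatfix]{revtex4}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newenvironment{pf}{\par\noindent\emph{Proof.} }{\hfill$\square$\par\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Communities Revealed by Cycle-Rich Sets in Corrupted Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article shows that cycles reveal the communities of a sparse network even after an adversary has rewired a small constant fraction of its nodes. The setting is the block model with $n$ nodes, $n^{\chi}$ communities, constant mean degree $d$, and a fraction $\lambda$ of the edges inside communities. Whenever $d\lambda^{1/\chi}>1$, a polynomial-time search for small sets with many independent cycles identifies nearly all of the 2-cores of the communities. An electrical rule then labels the other nodes, with an overall accuracy arbitrarily close to the best that any method can attain on the uncorrupted network. For $\chi>1/2$ the guarantee extends below the Kesten--Stigum bound, which earlier robust methods do not cross.
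\end{abstract}

\maketitle

\section{Introduction}

Many complex networks divide into \emph{communities}, and recovering this division from the edges alone is a basic task of network analysis (e.g.~\cite{GN}). Cycles are a natural tool, since a path that stays in a small group closes sooner than one that wanders through the whole network. Radicchi \emph{et al.}~\cite{Rad} ranked edges by the short cycles through them. Bagrow, Bollt and Costa~\cite{BBC} used the shells about each node to collect the edges on 3-, 4- and 5-cycles, and proposed that these edge sets separate the communities from the backbone between them. Their evidence consisted of two examples. Triangle counts have since been proved effective in geometric models~\cite{GMPS}.

The usual test of such a method is the sparse block model, with mean degree $d$ and signal strength $\lambda$. For a fixed number of communities, efficient recovery is possible above the Kesten--Stigum (KS) bound $d\lambda^2=1$ and is conjectured to be impossible below it (e.g.~\cite{DKMZ,AS}). Chin, Mossel, Sohn and Wein~\cite{CMSW} extended recovery above this bound to $n^\chi$ communities. They also found that the bound can be crossed when $\chi>1/2$: some positive fraction of the nodes can be labelled correctly once $d\lambda^{1/\chi}$ exceeds a constant times $(\log d)^2$. Carpentier, Giraud and Verzelen~\cite{CGV} gave algorithms for denser networks, and low-degree lower bounds, matching this threshold up to logarithmic factors in $n$. The same exponent appears as the log-density threshold for dense subgraphs~\cite{BCCFV}.

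Real networks do not follow a model exactly, so it matters whether a method survives adversarial changes. Robust algorithms are known above the KS bound (e.g.~\cite{DdNS,LMo,DdHS,MRW,DHLSS}). Most recently, Hopkins \emph{et al.}~\cite{HHMRS} combined robustness with optimal accuracy for two communities. We know of no efficient method for this model that tolerates a constant fraction of corruption below the KS bound.

Here we give such a method. It improves on the result of Ref.~\cite{CMSW} for $\chi>1/2$ in three ways. It tolerates the arbitrary rewiring of a constant fraction of the nodes. Its accuracy is arbitrarily close to the information-theoretic optimum, which we determine. Finally, it needs only $d\lambda^{1/\chi}>1$, with no logarithmic or constant loss. We keep the shells of Ref.~\cite{BBC}, but look in them for sets whose number of independent cycles is proportional to their size. One false edge can forge a cycle, whereas forging such a set takes proportionally many.

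Section~\ref{sec:model} describes the model and states the result. Section~\ref{sec:rich} studies cycle-rich sets, Section~\ref{sec:alg} turns them into an algorithm, and Section~\ref{sec:ex} works through two examples.

\section{Describing Corrupted Networks}\label{sec:model}

Fix $a>1$, $b>0$ and $0<\chi<1$. Let $q=n^{\chi+o(1)}$ be an integer and put
\begin{equation}
K=n/q,\qquad d=a+b,\qquad \lambda=a/d .
\end{equation}
Each of $n$ vertices receives an independent uniform label $\sigma_v\in\{1,\dots,q\}$. Pairs with equal labels are joined by an \emph{internal} edge with probability $a/K$, and other pairs by an \emph{external} edge with probability $b/n$, all independently. Call the result $G_0$. Up to $o(1)$, $d$ and $\lambda$ are the parameters of Ref.~\cite{CMSW}.

An \emph{$\eps$-corruption} of $G_0$ is any graph $G$ obtained by choosing a set $Z_0$ of at most $\eps n$ vertices and changing the edges that meet $Z_0$ at will. The adversary knows $G_0$, the labels and the algorithm. Adding or deleting $\eps n$ edges is a special case. The \emph{accuracy} of a labelling is the fraction of vertices on which it agrees with $\sigma$, maximized over permutations of the labels.

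Let $H$ be the graph of internal edges, $H_i$ its restriction to the $i$th community $V_i$, and $L_i$ the largest component of $H_i$. The 2-core of a graph is what remains after repeatedly deleting vertices of degree at most one. The 2-core $Q_i$ of $L_i$ is the \emph{core} of the community, and
\begin{equation}
C\equiv\bigcup_i E(Q_i)
\end{equation}
is the set of core edges. Define $\rho>0$ and $\theta$ by
\begin{equation}
\rho=1-e^{-a\rho},\qquad \theta=1-(1+a\rho)e^{-a\rho}.
\end{equation}
As in Ref.~\cite{BBC}, the shell $S_j$ about a vertex $v$ consists of the vertices at distance $j$. The ball $B_t(v)$ is the union of $S_0,\dots,S_t$.

The best possible accuracy is described by a tree. Let $\T$ be a Galton--Watson tree with root $o$ and Poisson$(d)$ offspring, and let $\T_t$ be its ball of radius $t$ about $o$. Each edge is \emph{open} independently with probability $\lambda$, and the components formed by the open edges are \emph{clusters}. Let $M$ be the set of vertices on doubly infinite open paths. The root has Poisson$(a\rho)$ open edges leading to infinite open paths, so $\Pr(o\in M)=\theta$.

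If $o\notin M$, give each edge of $\T_t$ between $S_{j-1}$ and $S_j$ the conductance
\begin{equation}\label{eq:cond}
\lambda^j/(1-\lambda).
\end{equation}
Hold $o$ at potential one and ground $M\cap\T_t$. Let $I_t(\Gamma)$ be the current absorbed by the grounded vertices of a cluster $\Gamma$, and $I_t$ the total current. Set
\begin{equation}\label{eq:pstar}
p_*=\theta+\lim_{t\to\infty}\E\left[\mathbf 1_{o\notin M}\,\frac{\max_\Gamma I_t(\Gamma)}{1+I_t}\right].
\end{equation}
We write ``whp'' for ``with probability tending to one as $n\to\infty$''.

\begin{theorem}\label{thm}
(i) The limit in Eq.~(\ref{eq:pstar}) exists. Every estimator, even with unlimited time and access to $G_0$ itself, has expected accuracy at most $p_*+o(1)$.

(ii) Suppose that
\begin{equation}\label{eq:thr}
d\lambda^{1/\chi}>1,\quad\text{equivalently}\quad a>d^{1-\chi}.
\end{equation}
For every $\eta>0$ there are $\eps>0$ and a deterministic polynomial-time algorithm with the following property. Whp, for every $\eps$-corruption $G$ of $G_0$, the algorithm returns an edge set $F$ with $|F\sd C|\le\eta n$ and a labelling of accuracy at least $p_*-\eta$.
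\end{theorem}

The algorithm is given $q$, and its constants, like $\eps$, depend only on $a,b,\chi,\eta$.

We use some standard properties of random graphs. By Chernoff bounds, whp every community has $(1+o(1))K$ vertices and at most $aK$ internal edges, and all degrees in $G_0$ are at most $\log n$.

We say that \emph{most communities} have a property if a given community has it whp. Then whp all but $o(q)$ communities have it. A given community has $m=K+O(\sqrt K)$ vertices in probability, and for such $m$ the random graphs $G(m,a/K)$ and $G(m,a/m)$ are contiguous. Most communities therefore satisfy the following; see Refs.~\cite{Pit,FK} for (P1)--(P3).

\begin{itemize}
\item[(P1)] $L_i$ has $(\rho+o(1))K$ vertices and every other component of $H_i$ has $o(K)$. The core has $(\theta+o(1))K$ vertices and $(a\rho^2/2+o(1))K$ edges.
\item[(P2)] The squared degrees in $H_i$ sum to at most $A^2K$, where $A=a+1$. By Cauchy--Schwarz, the degree sum in $H_i$ of any set $X$ satisfies $\vol(X)\le A\sqrt{|X|K}$.
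\item[(P3)] For each $\zeta>0$ there is $\kappa(\zeta)>0$ such that every set $X$ of at most $\kappa(\zeta)K$ vertices spans at most $(1+\zeta)|X|$ edges of $H_i$.
\item[(P4)] For each $\kappa>0$ there is $\psi(\kappa)>0$ such that every partition of $L_i$ into two parts of at least $\kappa K$ vertices is crossed by at least $\psi(\kappa)K$ edges.
\end{itemize}

Property (P4) is due to Luczak and McDiarmid~\cite{LM}. It also holds for $Q_i$. Indeed, $L_i$ is $Q_i$ with trees attached, so a partition of $Q_i$ extends to $L_i$ with no new crossing edge. Only finitely many values of $\zeta$ and $\kappa$ will be used.

Finally, $G_0$ looks locally like $\T$. In a breadth-first exploration, each vertex has asymptotically Poisson$(a)$ new internal neighbors and Poisson$(b)$ new external ones, and the latter have nearly uniform labels. For fixed $t$, the ball about a random vertex is thus within $o(1)$ in total variation of $\T_t$, with open edges internal and with uniformly random distinct labels on the clusters. Two such explorations are asymptotically independent, so the frequencies of the possible balls, with internal edges marked, converge in probability.

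This convergence extends to core membership, with $M$ playing the part of the cores. A core vertex whose $s$-ball is a tree is the midpoint of an internal path of length $2s$. The limiting fraction of such midpoints decreases to $\theta$ as $s\to\infty$, and $\theta$ is also the fraction of core vertices. Hence, in both $G_0$ and $\T$, this local test errs with probability tending to zero as $s\to\infty$.

\section{Describing Cycle-Rich Sets}\label{sec:rich}

For $0<c\le1$, call a vertex set $U$ of a graph \emph{$c$-rich} if every $T\subseteq U$ meets at least $(1+c)|T|$ of the edges spanned by $U$. Taking $T=U$ shows that $U$ carries at least $c|U|$ independent cycles. We first show that a rich set of sublinear size consists mainly of large pieces of cores, unless it contains many corrupted vertices.

\begin{lemma}\label{lem:pure}
Fix $\zeta,\delta\in(0,1)$. Whp there is a set $Z_1$ of $o(n)$ vertices for which the following holds. Let $Z\supseteq Z_1$, and let $G'$ be a graph of maximum degree at most $\Delta$ such that $G'-Z$ is a subgraph of $G_0$. Let $U$ be $c$-rich in $G'$, with $|U|\le n^{1-\delta}$, and put
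\[
w=\zeta|U|+\Delta|U\cap Z| .
\]
Then (a) at most $4w/c$ vertices lie in components of $H[U\setminus Z]$ of size less than $\kappa(\zeta)K$, and (b) at most $18w/c^2$ edges of $G'[U]$ are outside $C$.
\end{lemma}

\begin{pf}
We begin by bounding the external edges in every small set. Condition on the labels and on $H$, whose degrees are at most $\log n$. Consider sets $X$ of $u\le n^{1-\delta}$ vertices for which $H[X]$ has $k$ components. Such a set is specified by a vertex in each component, the component sizes, and a walk around a spanning tree of each component. Their number is at most
\[
\binom nk 2^u(\log n)^{2u}\le\Big(\frac nu\Big)^k(2e\log^2n)^u .
\]
External edges are independent of $H$. The probability that $X$ spans at least $m=\lceil k+\zeta u\rceil$ of them is at most
\[
\Big(\frac{ebu^2}{2mn}\Big)^m\le\Big(\frac{ebu}{\zeta n}\Big)^{k+\zeta u}.
\]
The product of these bounds is $[O(n^{-\delta\zeta}\log^2n)]^u$, whose sum over $1\le k\le u$ is $o(1)$. So whp every such $X$ spans at most $k+\zeta|X|$ external edges.

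Let $Z_1$ consist of the communities violating (P1) or (P3), together with the vertices on internal cycles of length at most $1/\zeta$. The latter number $O(q)$ in expectation, so whp $|Z_1|=o(n)$.

Call a component of $H[U\setminus Z]$ \emph{small} if it has fewer than $\kappa(\zeta)K$ vertices, and \emph{large} otherwise. A small component with $x$ vertices has at most $x-1+2\zeta x$ edges. If $x\le1/\zeta$ this is because it is a tree, and otherwise it follows from (P3).

Let the $k_0$ small components have union $U_0$. There are at most $|U|/(\kappa(\zeta)K)\le\zeta|U|$ large ones, so $U\setminus Z$ spans at most $k_0+2\zeta|U|$ external edges. The small components contain at most $|U_0|-k_0+2\zeta|U|$ internal edges. At most $\Delta|U\cap Z|$ edges of $G'[U]$ meet $Z$. Richness gives
\[
(1+c)|U_0|\le|U_0|+4w ,
\]
which is (a).

The edges of $G'[U]$ that are external or meet $Z$ now number at most $|U_0|+2w\le6w/c$. The same bound holds for the edges in small components. By (P1), each large component lies in some $L_i$. Let $T$ be the set of non-core vertices in large components. Every non-core edge of $L_i$ is the first edge on the path from a non-core vertex to $Q_i$. The large components therefore contain at most $|T|$ non-core edges, and these include all their edges that meet $T$. Richness gives $(1+c)|T|\le|T|+6w/c$, so $|T|\le6w/c^2$. Adding the three bounds proves (b).
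\end{pf}

A large piece of a community is enough to find nearly all of its core, even after deletions.

\begin{lemma}\label{lem:spread}
For all $\kappa,\eta>0$ there are an integer $R\ge1$ and $\eps'>0$ such that most communities have the following property. Let $|Y|\le\eps'K$, and let $X$ be a connected set of at least $\kappa K$ vertices in $H_i-Y$. Let $W$ consist of the vertices within distance $R$ of $X$ in $H_i-Y$. Then the 2-core of $H[W]$ contains all but $\eta K$ edges of $Q_i$.
\end{lemma}

\begin{pf}
Choose $\kappa_1<\theta/3$ with $A\sqrt{2\kappa_1}\le\eta$, and then $\kappa_2\le\min(\kappa,\kappa_1)$ with $2A\sqrt{\kappa_2}<\psi(\kappa_1)$. Put $\eps'=\psi(\kappa_2)^2/(2A^2)$ and $R=\lceil2/\eps'\rceil$.

By (P1), $X\subseteq L_i$. Grow $X$ one shell at a time in $H_i-Y$. While it misses at least $\kappa_2K$ vertices of $L_i$, at least $\psi(\kappa_2)K$ edges of $H_i$ leave it. By (P2) these reach at least $2\eps'K$ vertices, of which at least $\eps'K$ avoid $Y$. This cannot continue for $R$ steps. Hence $Y'=V(Q_i)\setminus W$ has fewer than $\kappa_2K$ vertices.

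Now strip vertices of degree at most one from $Q_i-Y'$, one at a time. Let $T$ be the set stripped at some stage, and $f$ the number of edges of $Q_i$ leaving $T$. At most $|T|+\vol(Y')$ edges of $Q_i$ meet $T$. At least $|T|+f/2$ do, since all degrees in $Q_i$ are at least two. Thus
\[
f\le2\vol(Y')\le2A\sqrt{\kappa_2}\,K<\psi(\kappa_1)K .
\]
By (P4) for $Q_i$, the set $T$ never reaches size $\lceil\kappa_1K\rceil$. What survives lies in the 2-core of $H[W]$, and at most $\vol(T\cup Y')\le\eta K$ edges are lost.
\end{pf}

It remains to locate a first piece. If $N$ is Poisson$(a\rho)$, then $a\rho^2=\E[N;N\ge2]>2\theta$. We may therefore fix $c\in(0,1)$ with
\begin{equation}\label{eq:c}
(1+2c)\theta<a\rho^2/2 .
\end{equation}

\begin{lemma}\label{lem:ball}
For $1<a'<a$ put $\ell=\lceil\log_{a'}K\rceil$. There is $\eps_1\in(0,1)$ such that most communities have the following property. Whenever $|Y|\le\eps_1K$, some ball of radius $\ell$ in $H_i-Y$ contains a nonempty set spanning at least $1+c$ edges per vertex.
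\end{lemma}

\begin{pf}
Take $a'<a_1<a_2<a$ and a small $\gamma>0$. Condition on $|V_i|=(1+o(1))K$ and fix $Y$ with $|Y|\le\gamma K$. We show that, except with exponentially small probability, $H_i-Y$ has a ball of radius at most $\log_{a_1}K$ with at least $\gamma K$ vertices.

Let $z_0=1$ and $z_{j+1}=\lceil a_1z_j\rceil$. An \emph{attempt} takes an unused vertex of $V_i\setminus Y$ as its layer $0$. Given layer $j$, it exposes the edges from that layer to the unused vertices of $V_i\setminus Y$. If there are at least $z_{j+1}$ neighbors, exactly $z_{j+1}$ of them are used as the next layer; otherwise the attempt fails. It succeeds on reaching a layer of size at least $\gamma K$. For $\gamma\le1/a_1$ that layer has index at most $\log_{a_1}K$.

An attempt that has reached layer $j$ has used at most $hz_j$ vertices, where $h=a_1/(a_1-1)$. Make attempts until one succeeds or the failures have used at least $\gamma K$ vertices. At each exposure, at least $(1-(h+3)\gamma)K$ vertices are unused, and the edges in question have not been examined before. The number of neighbors of layer $j$ is therefore binomial, with mean at least $a_2z_j$ if $\gamma$ is small.

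By Chernoff's bound, failure at layer $j$ has conditional probability at most $e^{-\beta z_j}$, where $\beta=(a_2-a_1)^2/(2a_2)$. So each attempt succeeds with conditional probability at least $p_0=\prod_j(1-e^{-\beta z_j})>0$. If $J$ is the number of vertices it uses, then for a small constant $\tau>0$, given the past,
\begin{align*}
\E[e^{\tau J};\text{failure}]&\le1-p_0+\sum_je^{-\beta z_j}(e^{\tau hz_j}-1)\\
&\le1-p_0/2 .
\end{align*}
The process thus stops without success after exactly $k$ attempts with probability at most $(1-p_0/2)^ke^{-\tau\gamma K}$. The sum over $k$ is $O(e^{-\tau\gamma K})$.

For small $\eps_1\le\gamma$ there are at most $e^{\tau\gamma K/2}$ sets $Y\subseteq V_i$ of size at most $\eps_1K$, so whp the ball exists for all of them. Apply Lemma~\ref{lem:spread} to it with $\kappa=\gamma$ and $\eta=c\theta/2$, decreasing $\eps_1$ if necessary. The enlarged ball has radius at most $\log_{a_1}K+O(1)\le\ell$. Its intersection with $Q_i$ has at most $(\theta+o(1))K$ vertices and, by Eq.~(\ref{eq:c}), at least $(1+3c/2)\theta K$ edges.
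\end{pf}

\section{Cycle-Rich Sets and Communities}\label{sec:alg}

Under Eq.~(\ref{eq:thr}) we can fix $a'<a$ and $d'>d$ with $a'>(d')^{1-\chi}$. For $\ell$ as in Lemma~\ref{lem:ball}, there is then $\delta\in(0,1)$ such that, for large $n$,
\begin{equation}\label{eq:small}
(d')^{\ell}\le n^{1-2\delta}.
\end{equation}
This is the only use of the threshold. A ball of radius $\ell$ is large enough for Lemma~\ref{lem:ball}, and after pruning it will be small enough for Lemma~\ref{lem:pure}.

\subsection{Finding the Core Edges}

The first three steps use integers $r$ and $R$, chosen below, and $\Delta=\lfloor(d')^r\rfloor$.

\emph{Step 1: prune.} While some vertex has degree at least $2\Delta$, delete it and put a mark on $2\Delta$ of its neighbors. Delete a vertex as soon as it has $2\Delta$ marks. (This is a deterministic variant of the degree pruning in Ref.~\cite{DdHS}.) Then delete, simultaneously, all vertices whose $r$-balls have more than $\Delta$ vertices. Call the remaining graph $G_1$ and the deleted set $Y_0$.

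\emph{Step 2: extract.} Work in a copy of $G_1$. While some ball of radius $\ell$ contains a nonempty set with at least $1+c$ edges per vertex, find a subset of that ball with the most edges per vertex, record it, and delete it from the copy. Such a subset is found in polynomial time by maximum flows~\cite{Gol}. This yields disjoint sets $U_1,U_2,\dots$

\emph{Step 3: complete.} Let $D_j$ be the vertex set of the 2-core of the subgraph of $G_1$ induced on the vertices within distance $R$ of $U_j$. Return
\begin{equation}
F=\bigcup_jE(G_1[D_j]).
\end{equation}

In $G_1$, every $r$-ball has at most $\Delta$ vertices. Hence degrees are less than $\Delta$, and every $t$-ball has at most $\Delta^{\lceil t/r\rceil}\le\Delta(d')^t$ vertices. By Eq.~(\ref{eq:small}), all the sets $U_j$ and $D_j$ have size at most $n^{1-\delta}$ for large $n$. Since the $U_j$ are disjoint, a vertex belongs to at most $\Delta^R$ of the $D_j$.

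Each $U_j$ is $c$-rich, because removing a subset from it cannot increase its number of edges per vertex. In particular it has minimum degree at least two, so $U_j\subseteq D_j$.

Each $D_j$ is $c'$-rich, with $c'=\min(c,1/(2R))$. To see this, note that a shortest path from a vertex of $D_j$ to $U_j$ joins two vertices of the 2-core, and so lies in it. Give each vertex of $D_j\setminus U_j$ a parent one step closer to $U_j$. A set $T\subseteq D_j\setminus U_j$ meets its $|T|$ parent edges. At least $|T|/R$ of its vertices have no child in $T$. Each of these has a further edge in $G_1[D_j]$, which is not the parent edge of any vertex of $T$. An edge is counted at most twice in this way, so $T$ meets at least $(1+1/(2R))|T|$ edges. For a general $T\subseteq D_j$, add the edges inside $U_j$ that meet $T\cap U_j$.

Pruning removes few vertices. Let $n_r$ be the number of vertices whose $r$-ball in $G_0$ has more than $\Delta$ vertices. Since $\E|\T_r|\le(r+1)d^r$, Markov's inequality and local convergence give $n_r\le2(r+1)(d/d')^rn$ whp.

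In the first part of Step 1, at most $n_r+\eps n$ rounds begin at a vertex that lies in $Z_0$ or has degree above $\Delta$ in $G_0$. Every other round puts at least $\Delta$ marks on $Z_0$, so there are at most $2\eps n$ of those. Marks delete no more vertices than there are rounds. A vertex deleted in the second part is either counted by $n_r$, or is within distance $r$ of $Z_0$ in a graph with degrees below $2\Delta$. Altogether,
\begin{equation}\label{eq:pruned}
\frac{|Y_0|}n\le6(r+1)\Big(\frac d{d'}\Big)^r+\big(6+(2\Delta)^r\big)\eps .
\end{equation}

\begin{proposition}\label{prop:edges}
For every $\xi>0$ one can choose $r$, $R$ and $\eps>0$, with $\Delta\eps\le\xi$, so that whp every $\eps$-corruption gives $|F\sd C|\le\xi n$ and $|Y_0|\le\xi n$.
\end{proposition}

\begin{pf}
Assume $\xi<1$ and put $\eta=\xi/(2+3a)$. With $\eps_1$ from Lemma~\ref{lem:ball}, choose the constants in this order.
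\begin{enumerate}
\item Put $\zeta_1=c\eps_1\eta/16$.
\item Take $R$ and $\eps'$ from Lemma~\ref{lem:spread} for $\kappa(\zeta_1)$ and $\eta$. Put $\eps_2=\min(\eps',\eps_1/2)$.
\item Take $r$ with $6(r+1)(d/d')^r\le\eps_2\eta/2$.
\item Put $\zeta_2=\eta(c')^2/(36\Delta^R)$.
\item Take $\eps$ with $2\Delta\eps\le\min(\zeta_1,\zeta_2)$ and $(8+(2\Delta)^r)\eps\le\eps_2\eta/2$.
\end{enumerate}
Let $Z$ be the union of $Z_0$ and the sets $Z_1$ of Lemma~\ref{lem:pure} for $\zeta_1$ and $\zeta_2$, so that $|Z|\le2\eps n$. By Eq.~(\ref{eq:pruned}), the set $Y=Y_0\cup Z$ has at most $\eps_2\eta n$ vertices. Note that $H-Y$ is a subgraph of $G_1$.

Summing Lemma~\ref{lem:pure}(b) over the $D_j$ gives
\[
|F\setminus C|\le\frac{18\Delta^R(\zeta_2+2\Delta\eps)n}{(c')^2}\le\eta n .
\]

For the other direction, discard the $o(q)$ communities for which Lemma~\ref{lem:spread} or~\ref{lem:ball} fails, and the at most $\eta q$ with $|Y\cap V_i|>\eps_2K$. In each remaining community, more than $\eps_1K/2$ vertices outside $Y$ belong to $\bigcup_jU_j$. Otherwise, by Lemma~\ref{lem:ball}, Step 2 would not have stopped.

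By Lemma~\ref{lem:pure}(a), the small components of all the graphs $H[U_j\setminus Z]$ together hold at most
\[
4(\zeta_1+2\Delta\eps)n/c\le\eps_1\eta n/2
\]
vertices. So all but $\eta q$ of the remaining communities contain a large component of some $H[U_j\setminus Z]$. This component is connected, avoids $Y$, and has at least $\kappa(\zeta_1)K$ vertices. By Lemma~\ref{lem:spread}, $D_j$ spans all but $\eta K$ edges of that community's core.

Every community has at most $aK$ internal edges, so $|C\setminus F|\le(1+3a)\eta n$. All the random events used depend on $G_0$ and $\sigma$ alone, so the bounds hold for all corruptions at once.
\end{pf}

\subsection{Separating the Cores}

We cannot simply take the components of $F$, because its few false edges may join all the cores together. We use a semidefinite program instead. Its analysis through the expansion of the planted parts follows an idea from semirandom partitioning~\cite{MMV}.

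\emph{Step 4: separate.} Find unit vectors $x_v$ that minimize $\sum_{uv\in F}|x_u-x_v|^2$, to within an additive error of one, subject to
\begin{equation}\label{eq:sdp}
x_u\cdot x_v\ge0,\qquad\sum_vx_u\cdot x_v\le(\theta+\xi)K
\end{equation}
for all vertices. Call $u$ and $v$ \emph{similar} if both meet $F$ and $x_u\cdot x_v\ge1/2$. A partition \emph{errs} on a pair if it separates similar vertices or groups dissimilar ones. For any such relation, the polynomial-time algorithm of Charikar, Guruswami and Wirth~\cite{CGW} finds a partition with at most four times the least possible number of errors. Run it and return the $q$ largest parts $P_1,\dots,P_q$, adding empty sets if needed.

\begin{proposition}\label{prop:parts}
For every $\eta>0$ and all sufficiently small $\xi>0$, whp every $F$ with $|F\sd C|\le\xi n$ gives, after renumbering, $\sum_i|P_i\sd V(Q_i)|\le\eta n$.
\end{proposition}

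\begin{pf}
We write $Q_i$ also for its vertex set. Fix a small $\kappa>0$ and take $\xi$ small in terms of $\kappa$. Implied constants depend only on $a$.

Give a common vector to the vertices of each core of size at most $(\theta+\xi)K$, and use orthogonal vectors otherwise. This is feasible and costs at most $2|F\setminus C|+o(n)$. Feasible vectors have $|x_u-x_v|^2\le2$, so the computed solution satisfies
\[
\sum_{uv\in C}|x_u-x_v|^2\le3\xi n .
\]
All but $(3\sqrt\xi+o(1))q$ cores satisfy (P1) and (P4) and contribute at most $\sqrt\xi K$ to this sum. In such a core, the edge lengths $|x_u-x_v|$ sum to at most $\sqrt a\,\xi^{1/4}K$ by Cauchy--Schwarz.

Cut this core by a random hyperplane through the origin~\cite{GW}. Two vertices are separated with probability equal to their angle divided by $\pi$, which lies between $|x_u-x_v|/\pi$ and $|x_u-x_v|/2$. If $f$ edges are cut, (P4) shows that the smaller side has at most $\kappa K+f/\psi(\kappa)$ vertices. Counting separated pairs and taking expectations,
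\[
\sum_{u,v\in Q_i}|x_u-x_v|\le2\pi K^2\Big(\kappa+\frac{\sqrt a\,\xi^{1/4}}{\psi(\kappa)}\Big).
\]
Since $1-x_u\cdot x_v\le|x_u-x_v|$, and each of the other cores has $O(K^2)$ pairs,
\begin{equation}\label{eq:inside}
\sum_i\sum_{u,v\in Q_i}(1-x_u\cdot x_v)=O(\kappa)nK .
\end{equation}

At most $(\theta+3\xi)n$ vertices meet $F$ or lie in a core. By Eq.~(\ref{eq:sdp}), their inner products sum to at most $(\theta^2+O(\xi))nK$. By Eq.~(\ref{eq:inside}), pairs in a common core already contribute $(\theta^2-O(\kappa))nK$. The other pairs, whose inner products are nonnegative, contribute $O(\kappa)nK$.

Thus the partition into cores and singletons errs on $O(\kappa)nK$ pairs. So does the computed partition, and the two partitions disagree on $O(\kappa)nK$ pairs. A vertex of $Q_i$ lying in a part $P$ belongs to $|P\sd Q_i|$ of these pairs, whence
\[
\sum_i|Q_i|\min_P|P\sd Q_i|=O(\kappa)nK .
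\]
All but $O(\sqrt\kappa)q$ cores therefore have size $(\theta+o(1))K$ and a \emph{matched} part $P$ with $|P\sd Q_i|\le\sqrt\kappa K$. For small $\kappa$ the matched parts are distinct and larger than $\theta K/2$.

The squared sizes of all parts sum to $(\theta^2+O(\kappa))nK$, so those of the unmatched parts sum to $O(\sqrt\kappa)nK$. Only $O(\sqrt\kappa)q$ unmatched parts can then exceed $\theta K/2$, and the $q$ largest parts include all but $O(\sqrt\kappa)q$ matched ones. The $O(\sqrt\kappa)q$ unmatched parts among them hold $O(\sqrt\kappa)n$ vertices, by Cauchy--Schwarz. The total error is $O(\sqrt\kappa)n$.
\end{pf}

\subsection{Labelling the Remaining Vertices}

\emph{Step 5: label.} Give the vertices of $P_i$ the label $i$. For any other vertex $v$ whose $t$-ball in $G_1$ is a tree, put the conductances of Eq.~(\ref{eq:cond}) on that ball. Hold $v$ at potential one, ground the vertices of all the $P_i$, and choose the $i$ for which $P_i$ absorbs the most current. Break ties in favor of the set containing the lowest-numbered vertex of the ball. Label all remaining vertices arbitrarily.

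By symmetry, the vertex numbers induce an independent uniform order on a random ball of $G_0$. The corresponding \emph{current rule} on $\T_t$ grounds $M$, breaks ties by such an order, and succeeds if it chooses the root's cluster. It always succeeds when $o\in M$.

The conductances are those used by Lyons~\cite{Lyo} for percolation on trees. Following Mossel, Neeman and Sly~\cite{MNS}, we compare the rule with an observer who knows the truth on a distant shell. This observer sees $\T_t$ and the partition of $S_t$ by clusters, and tries to name a vertex of $S_t$ in the root's cluster. Let $p_t$ be the best probability of success.

\begin{lemma}\label{lem:tree}
The limit in Eq.~(\ref{eq:pstar}) exists. Both $p_t$ and the success probability of the current rule tend to $p_*$.
\end{lemma}

\begin{pf}
Let $\mathcal F_t$ record $\T$, the partition of $S_t$, and the states of all edges beyond $S_t$. The extra information does not change $p_t$. It determines $M$, and also the partition of $S_{t+1}$. The parent of a correct answer in $S_{t+1}$ is a correct answer in $S_t$, so $p_t$ is nonincreasing and converges.

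Let $M_t$ consist of $S_t$ and the vertices on paths joining two vertices of $S_t$ in the same cluster. Then $M\cap\T_t\subseteq M_t$. Given $\mathcal F_t$, the edges of these paths are open. The other edges of $\T_t$ are open independently with probability $\lambda$, conditioned on forming no open path between two vertices of $M_t$.

Suppose $o\notin M_t$, and cut off the tree at the vertices of $M_t$ first met from $o$, which we call terminals. For a nonterminal $u$, consider the allowed configurations of the subtree below $u$. Let $y_u(z)$ be the weight of those joining $u$ to the terminal $z$, divided by the weight of those joining $u$ to no terminal. Put $y_u=\sum_zy_u(z)$.

If $z$ is a child of $u$, then $y_u(z)=\lambda/(1-\lambda)$. If $z$ lies below a nonterminal child $v$, then
\[
y_u(z)=\frac{\lambda y_v(z)}{\lambda+(1-\lambda)(1+y_v)}=\frac{\lambda y_v(z)}{1+(1-\lambda)y_v}.
\]
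This is the law for a conductance $\lambda/(1-\lambda)$ in series with a conductance $\lambda y_v$, with the current divided in proportion to $y_v(z)$. By induction, $y_o(z)$ is the current into $z$ under Eq.~(\ref{eq:cond}) when all of $M_t$ is grounded. The conditional probability that the root attaches to $M_t$ at $z$ is
\[
\phi_z=y_o(z)/(1+y_o).
\]

Now ground only $M\cap\T_t$. For $z\in M\cap\T_t$ let $\phi'_z$ be the new current into $z$ divided by $1+I_t$, and put $\phi'_z=0$ otherwise. By the maximum principle, no potential decreases. So the currents into $M$ do not decrease, and the current out of the root does not increase. Hence $\phi'_z\ge\phi_z$ on $M$ and $\sum_z\phi'_z\le\sum_z\phi_z$, which gives
\begin{equation}\label{eq:tv}
\sum_z|\phi_z-\phi'_z|\le2\sum_{z\notin M}\phi_z .
\end{equation}

Let $\mathcal E_t$ be the event that the root's cluster meets $M_t$ and that its vertex in $M_t$ nearest the root is outside $M$. This includes the case $o\in M_t\setminus M$. For $o\notin M_t$, the right side of Eq.~(\ref{eq:tv}) is $2\Pr(\mathcal E_t\mid\mathcal F_t)$. The observer maximizes the sum of $\phi$ over a cluster, while the current rule maximizes the sum of $\phi'$. Both succeed when $o\in M$. It follows that the rule's success probability, and the $t$th term of the sequence defining $p_*$, are each within $2\Pr(\mathcal E_t)$ of $p_t$.

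If the root's cluster is finite, it misses $M_t$ for large $t$. If it is infinite, it almost surely contains a doubly infinite path, and it consists of its part in $M$ with finite trees attached. Once $t$ exceeds the depth of the attached tree containing $o$, the event $\mathcal E_t$ fails. Thus $\Pr(\mathcal E_t)\to0$.
\end{pf}

We can now prove part (ii) of Theorem~\ref{thm}. Choose $t$ so that the current rule succeeds with probability at least $p_*-\eta/2$. By local convergence, Step 5 applied to $G_0$ and the true cores has accuracy at least $p_*-\eta/2-o(1)$ whp. Choose $N$ with $\Pr(|\T_{2t}|>N)\le\eta/8$.

Let $W$ be the union of $Y_0$, $Z_0$, the neighbors of $Z_0$ in $G_1$, and the sets $P_i\sd V(Q_i)$. By Propositions~\ref{prop:edges} and~\ref{prop:parts}, we can arrange that $|W|\le\eta n/(8N)$ and $|F\sd C|\le\eta n$.

If the $t$-ball of $v$ in $G_0$ avoids $W$, Step 5 sees the same ball and the same grounded sets as it would with the true data. If this ball contains $u\in W$ and $|B_{2t}(v)|\le N$, then $|B_t(u)|\le N$, so there are at most $N|W|$ such $v$. At most $(\eta/8+o(1))n$ vertices have $|B_{2t}(v)|>N$. The accuracy is therefore at least $p_*-3\eta/4-o(1)$. Every step takes polynomial time, and part (ii) follows.

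\subsection{The Best Possible Accuracy}

For part (i), let $\hat\sigma$ be any estimator based on $G_0$. We first remove the maximum over permutations. Sample each vertex independently with probability $K^{-1/2}$ and reveal its label. For a fixed permutation and fixed $\eta\in(0,1)$, the sample estimates the fraction of agreement to within $\eta$, except with probability $2\exp(-\eta^2q\sqrt K/3)$. This is $o(1/q!)$, so the permutation that is best on the sample is within $o(1)$ of the best, in expectation.

The sample whp avoids the $t$-ball of a random vertex $v$. Up to $o(1)$, the expected accuracy is therefore at most the best probability of guessing $\sigma_v$ from $G_0$ and the labels outside $B_{t-1}(v)$.

The posterior weight of a labelling of $B_{t-1}(v)$ is a product over the edges and non-edges that meet this ball. The size of the ball is bounded in probability, and all communities have size $(1+o(1))K$. The non-edges at each of its vertices thus contribute $e^{-d}(1+o(1))$, uniformly over labellings. Hence, up to $o(1)$ in total variation, the posterior depends only on $B_t(v)$ and the labels of its last shell.

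We may now replace this ball by $\T_t$ with random distinct labels on the clusters. The labels on $S_t$ reveal only its partition, and the label of a cluster that misses $S_t$ is guessed with probability $o(1)$. The expected accuracy is at most $p_t+o(1)$ for every $t$. Together with Lemma~\ref{lem:tree}, this completes the proof of Theorem~\ref{thm}.

\section{Application Examples}\label{sec:ex}

We apply the theorem to a family of networks below the KS bound, and then show why testing edges for individual cycles would not suffice.

\subsection{Networks with Mostly External Edges}

Take $\chi=2/3$, for which Eq.~(\ref{eq:thr}) reads $d<a^3$, while the KS condition is $d<a^2$. The observer of Lemma~\ref{lem:tree} succeeds only if the root's cluster reaches $S_t$, so
\begin{equation}
\theta\le p_*\le\rho .
\end{equation}
For $a=10$ and $b=980$, about 99\% of the edges are external and $d\lambda^2\approx0.1$. Nevertheless $\theta>0.999$, so more than 99.9\% of the vertices are labelled correctly when $n$ is large and $\eps$ is a small enough constant.

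More generally, put $d=a^3/2$ and let $a$ be large. Then $d\lambda^{3/2}=\sqrt2$ and $d\lambda^2=2/a$, so neither sufficient condition of Ref.~\cite{CMSW} holds, even without corruption. Theorem~\ref{thm} applies, and $p_*\to1$ as $a\to\infty$.

\subsection{Networks with Forged Cycles}

The matrix of mean degrees between communities has the eigenvalue $d-b/q$ once and $a-b/q$ with multiplicity $q-1$. Taking the trace of its $j$th power shows that the expected number of $j$-cycles in $G_0$ is at most
\begin{equation}
(d^j+qa^j)/(2j).
\end{equation}
Cycles of any fixed length, including those used in Ref.~\cite{BBC}, therefore cover only $o(n)$ edges.

Longer cycles are easy to forge. The 2-core of $G_0$ has $m\le dn$ edges whp, and it includes every external edge joining two community cores. Fix $s\ge2$. The adversary draws $\eps n$ independent non-backtracking random walks of $s$ edges in this 2-core, each from a uniform directed edge, and joins the two ends of each walk. The result is an $\eps$-corruption.

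The uniform distribution on directed edges is stationary for these walks. All but $o(n)$ edges have a tree as their $s$-neighborhood. Such an edge of the 2-core lies on a given walk with probability $s/m$, and that walk is then a path. The edge thus ends up on an $(s+1)$-cycle with probability at least $1-e^{-\eps s/d}$, whether it is internal or external.

Each forged cycle, however, spreads one added edge over $s+1$ vertices. By Lemma~\ref{lem:pure}, a small set that is $c$-rich and has a fixed positive fraction of its edges outside $C$ must contain a fixed positive fraction of vertices from $Z$. This is why rich sets remain informative.

\section{Concluding Remarks}

The proposal of Bagrow, Bollt and Costa~\cite{BBC}, that cycles found in the shells about a vertex expose communities, leads to an algorithm with a proof of optimality once single cycles are replaced by cycle-rich sets. Whenever $d\lambda^{1/\chi}>1$, it recovers nearly all core edges and comes arbitrarily close to the best possible accuracy $p_*$, despite the rewiring of a small constant fraction of the vertices.

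The result is asymptotic, and the fraction $\eps$ given by the proof is very small. We do not prove that efficient recovery fails below Eq.~(\ref{eq:thr}). For $\chi<1/2$ the KS condition is the weaker of the two, and robust optimal recovery between them is not covered here.

\end{document}
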